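\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Barc}{Bar}

\title{The mod-$\ell$ cohomology of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

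\begin{document}
\maketitle

\begin{abstract}
We study the continuous cohomology of reductive groups over a non-archimedean local field $F$ with coefficients in $\F_\ell$, where $\ell$ differs from the residual characteristic and is allowed to be non-banal. For every simply connected, absolutely almost simple group and every such $\ell$ not dividing the order of the Weyl group, we identify the cohomology with that of an explicit complex of polynomial differential forms on an alcove. For $\GL_n(F)$ we give a closed formula for the Betti numbers with no further condition on $\ell$, and we determine the cohomology ring when $\ell$ is odd and larger than $n$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a reductive group $G$ over a non-archimedean local field $F$ whose residue field $\F_q$ has characteristic $p$, and a prime $\ell\neq p$. The continuous cohomology $H^*(G(F),\F_\ell)$ consists of the self-extensions of the trivial representation in the category of smooth $\F_\ell$-representations (\cite{Fust}). It is thus the most basic homological invariant of that category. If $G$ is semisimple, its analogue with complex coefficients vanishes in positive degrees (\cite{CW}). The same holds mod $\ell$ if $\ell$ is banal, i.e.\ does not divide the pro-order of any compact open subgroup. Under hypotheses of this kind Dat and Orlik (\cite{Dat06,Orlik}) computed all extensions between generalized Steinberg representations.

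For non-banal $\ell$ the cohomology is typically non-zero in infinitely many degrees, and much less is known. Degree two is the subject of the theory of topological central extensions (\cite{Moore,PR}). If $G$ is split, $\ell$ divides $q-1$ and $\ell$ does not divide the order of the Weyl group, one can descend to a split torus; see \cite{Dat14,Venkatesh} for this setting. Quillen (\cite{Quillen72}) solved the corresponding problem for $\GL_n(\F_q)$ in 1972. To our knowledge the problem over $F$ has remained open, even for $\GL_n$.

In this paper we solve it in two settings. First, let $G$ be simply connected and absolutely almost simple, not necessarily split or tamely ramified, and suppose that $\ell$ does not divide the order of its Weyl group. To each face of an alcove we attach a polynomial ring, made from the invariants of the Weyl group of that face. We prove that $H^*(G(F),\F_\ell)$ is the cohomology of the alcove with coefficients in the differential forms on these rings (Theorem \ref{Thm-sc}). In particular, the Betti numbers depend only on the affine root datum, its Frobenius action, $\ell$, and $q$ modulo $\ell$. Second, let $\ell\ne p$ be arbitrary and let $e$ be the order of $q$ modulo $\ell$. We prove (Theorem \ref{Thm-GL}) that
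\begin{equation}\label{eqn-GL}
\sum_{n,i\geq 0}\dim H^i(\GL_n(F),\F_\ell)\,t^iz^n=\frac{1+tz}{1-z}\prod_{j\geq 1}\frac{(1+t^{2ej-1}z^e)(1+t^{2ej+1}z^e)}{(1-t^{2ej}z^e)^2},
\end{equation}
and we determine the ring structure if $\ell$ is odd and $\ell>n/e$. For groups other than $\GL_n$ we treat neither the ring structure nor the primes dividing the order of the Weyl group.

The starting point is the action on the Bruhat--Tits building, as in \cite{CW}. Pro-$p$ groups have no higher mod-$\ell$ cohomology, so the parahoric subgroups can be replaced by a diagram of finite reductive groups. Related decompositions were used by Knudson (\cite{Knudson}) for Laurent polynomial rings and by Aguad\'e--Ruiz and Foley (\cite{AR,Foley}) for Kac--Moody groups, with explicit computations for Kac--Moody groups of rank two. In that case the building is a tree. In higher rank one has to control the higher differentials of a spectral sequence, and most of this paper is devoted to that task.

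For simply connected groups we replace the diagram of classifying spaces by one with an action of $\F_\ell^\times$, whose weights leave no room for differentials. This use of weights is a well-known device (see e.g.\ \cite{CH}), and the computation for a single finite group goes back to Quillen (\cite{Quillen70}). For $\GL_n$ and small $\ell$ there are too few weights. There we treat all $n$ at once and identify the answer with the Hochschild homology of Quillen's algebra $\bigoplus_n H_*(\GL_n(\F_q),\F_\ell)$. The closest earlier computation is due to Galatius, Kupers and Randal-Williams (\cite[Theorem~7.1]{GKR}), who obtain the homology of $\GL_n(\F_q)$ with Steinberg coefficients from the same algebra.

\medskip
\textbf{Conventions and notation.}
We write $\cO$ for the ring of integers of $F$ and fix a uniformizer $\varpi$. Throughout, $\ell\neq p$ is a prime, $k=\F_\ell$, and $e$ is the order of $q$ in $k^\times$. Homology and cohomology have coefficients in $k$. The cohomology of a locally profinite group means its continuous cohomology, and locally profinite groups and spaces are assumed to be second countable. Groups of $\Fbar$-points are viewed as discrete groups.

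We use the usual sign rules for graded objects. We denote exterior algebras by $\Lambda[\,\cdot\,]$, where the generators square to zero also if $\ell=2$, and divided power algebras by $\Gamma[\,\cdot\,]$. For a space $X$ we write $X^\wedge$ for its Bousfield--Kan $k$-completion. If $\phi$ is a self-map of $X$, then $X^{h\phi}$ is the space of pairs consisting of a point $x$ and a path from $x$ to $\phi(x)$.

\section{Reduction to finite groups}

In this section we express the cohomology of $G(F)$ in terms of finite reductive groups. The only assumption on $\ell$ is that $\ell\neq p$.

\subsection{Locally constant cochains}

Let a locally profinite group $H$ act continuously on a locally profinite space $Y$. We denote by $C^*(H,Y)$ the complex of locally constant cochains on the nerve of the action groupoid. Thus $C^i(H,Y)$ consists of the locally constant functions $H^i\times Y\to k$. This complex is contravariant in the pair $(H,Y)$, and $C^*(H):=C^*(H,\mathrm{pt})$ computes $H^*(H)$.

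\begin{Lemma}\label{Lemma-cochains}\leavevmode
\begin{enumerate}
\item[(a)] If $Y$ is a finite union of open orbits, with stabilizers $H_\nu$, then the restriction $C^*(H,Y)\to\bigoplus_\nu C^*(H_\nu)$ is a quasi-isomorphism.
\item[(b)] A surjection of profinite groups with pro-$p$ kernel induces an isomorphism in cohomology.
\item[(c)] If $H$ acts with open stabilizers on a contractible simplicial set or ordered simplicial complex $Y_\bullet$, then $C^*(H)$ maps quasi-isomorphically to the total complex of $C^*(H,Y_\bullet)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The map $H\to H/H_\nu$ has a continuous section. This is standard for profinite groups, and we can apply that case to each orbit of a compact open subgroup. Hence the inclusion of $H_\nu$ into the action groupoid of $H/H_\nu$ is an equivalence of topological groupoids, which gives (a). Part (b) holds because taking invariants under a pro-$p$ group is exact on smooth $k$-representations. In (c) the sets $Y_s$ are discrete. For fixed $i$, the complex $C^i(H,Y_\bullet)$ is therefore the cochain complex of $Y_\bullet$ with coefficients in $C^i(H)$, and so it is a resolution of $C^i(H)$.
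\end{proof}

\subsection{A diagram of finite reductive groups}\label{Section-diagram}

Let $G$ be simply connected and absolutely almost simple. We recall some Bruhat--Tits theory (\cite{BT,Tits}). Fix a maximal split torus $A$ and an alcove in its apartment. Fix also an $F$-torus $S\supset A$ that becomes a maximal split torus over the maximal unramified extension $F^{\mathrm{ur}}$. By a \emph{face} we mean a non-empty face of the alcove, including the alcove itself. We write $f'\leq f$ if $f'$ lies in the closure of $f$.

The closed alcove is a simplex and a strict fundamental domain for the action of $G(F)$ on the building. The stabilizer $G_f$ of a face $f$ is the group of $\cO$-points of a parahoric group scheme $\mathcal G_f$. Let $\sG_f$ be the reductive quotient of its special fiber. This is a connected reductive $\F_q$-group, and $G_f\to\sG_f(\F_q)$ is surjective with pro-$p$ kernel. The reduction $\sS$ of $S$ is a maximal torus of every $\sG_f$.

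Let $A_f\subset A$ be the subtorus whose cocharacters span the direction of $f$. If $f'\leq f$, then the image of $\mathcal G_f$ in $\sG_{f'}$ is a parabolic subgroup with reductive quotient $\sG_f$. Its Levi subgroup containing $\sS$ is the centralizer of the reduction of $A_f$. This yields embeddings $\sG_f\hookrightarrow\sG_{f'}$ over $\F_q$, which are the identity on $\sS$ and are compatible with composition.

We order the vertices of the alcove. For a functor $\Phi$ from the poset of faces to cochain complexes, let $\Tot\Phi(f)$ be the total complex of
\[
\bigoplus_{\dim f=0}\Phi(f)\longrightarrow\bigoplus_{\dim f=1}\Phi(f)\longrightarrow\cdots ,
\]
formed with the simplicial signs. This construction preserves objectwise quasi-isomorphisms.

\begin{Prop}\label{Prop-diagram}
$H^*(G(F))$ is the cohomology of $\Tot C^*(\sG_f(\F_q))$.
\end{Prop}

\begin{proof}
By Lemma \ref{Lemma-cochains}(c) and (a), applied to the building, $H^*(G(F))$ is the cohomology of $\Tot C^*(G_f)$. The reduction maps $G_f\to\sG_f(\F_q)$ do not form a map of diagrams, so we pass to subgroups.

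Let $Q_f$ be the centralizer of $A_f$ in $G_f$. It still surjects onto $\sG_f(\F_q)$ by \cite[6.3 and 6.4]{MP}. If $f'\leq f$, then $A_{f'}\subset A_f$ and $G_f\subset G_{f'}$, so $Q_f\subset Q_{f'}$. The image of $Q_f$ in $\sG_{f'}$ centralizes the reduction of $A_f$ and hence lies in the Levi subgroup $\sG_f$. Therefore
\[
G_f\longleftarrow Q_f\longrightarrow\sG_f(\F_q)
\]
are maps of diagrams. Both induce isomorphisms in cohomology by Lemma \ref{Lemma-cochains}(b).
\end{proof}

\subsection{A cyclic model for the general linear groups}\label{Section-cyclic}

Let $\cV$ be the groupoid of finite-dimensional subspaces of $\F_q^\infty$ and linear isomorphisms. Let $\cZ_s\subset\cV^{s+1}$ be the full subgroupoid of tuples $(V_0,\dots,V_s)$ whose sum is direct. It is equivalent to $\cV^{s+1}$. We make $\cZ$ a simplicial groupoid as follows. For $0\le i<s$ the $i$-th face map replaces $V_i,V_{i+1}$ by their sum. The last face map removes $V_s$ and adds it to $V_0$. The degeneracies insert zero spaces.

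We have $\cZ=\coprod_n\cZ^{(n)}$ according to the total dimension $n$, which we call the \emph{rank}. The (co)homology of a simplicial groupoid is by definition that of the realization of its nerve.

\begin{Prop}\label{Prop-cyclic}
There is a ring isomorphism $H^*(\GL_n(F))\simeq H^*(\cZ^{(n)})$.
\end{Prop}

\begin{proof}
Put $H=\GL_n(F)$ and $K=\GL_n(\cO)$. Let $\mathcal L_s$ be the set of chains of lattices $L_0\supseteq\dots\supseteq L_s\supseteq\varpi L_0$ in $F^n$. The simplicial set $\mathcal L$ triangulates the enlarged building and is contractible (\cite[\S2]{Grayson}). Let $X_s$ be the set of decompositions $\F_q^n=V_0\oplus\dots\oplus V_s$. The action groupoids of $\GL_n(\F_q)$ on the sets $X_s$ form a simplicial subgroupoid of $\cZ^{(n)}$, and the inclusion is an equivalence in each degree.

For a decomposition $\cO^n=M_0\oplus\dots\oplus M_s$, let $\varpi_i\in H$ act by $\varpi$ on $M_i$ and by $1$ on the other summands. Let $P_s\subset H^{s+1}$ be the set of tuples $(g_0,\dots,g_s)$ for which there is such a decomposition with $g_{i-1}^{-1}g_i=\varpi_i$ for $1\leq i\leq s$. The decomposition is then unique. Deleting and repeating entries makes $P$ a simplicial space, and $(h,\kappa)\in H\times K$ acts on it by $g_i\mapsto hg_i\kappa^{-1}$. Setting $L_i=g_i\cO^n$ and $V_i=M_i/\varpi M_i$ defines simplicial maps of pairs
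\[
(H,\mathcal L)\longleftarrow(H\times K,P)\longrightarrow(\GL_n(\F_q),X).
\]

In degree $s$, the orbits of all three pairs are open and are indexed by the tuples $(n_0,\dots,n_s)$ of non-negative integers with sum $n$. The stabilizers are a parahoric subgroup, $\prod_i\GL_{n_i}(\cO)$ and $\prod_i\GL_{n_i}(\F_q)$, respectively. They surject compatibly onto $\prod_i\GL_{n_i}(\F_q)$ with pro-$p$ kernels. By Lemma \ref{Lemma-cochains}(a) and (b), both maps induce quasi-isomorphisms of total cochain complexes. They respect cup products, and Lemma \ref{Lemma-cochains}(c) completes the proof.
\end{proof}

\section{Cohomology of simply connected groups}

We keep the notation of Section \ref{Section-diagram} and assume in this section that $\ell$ does not divide the order of the absolute Weyl group $W$ of $G$. Put $\rho=\dim S$. The order of an irreducible Weyl group of rank $r$ is even and divisible by $r!$. Hence
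\begin{equation}\label{eqn-bound}
\ell\text{ is odd}\quad\text{and}\quad\ell>\rho .
\end{equation}
Let $W_f$ be the absolute Weyl group of $(\sG_f,\sS)$, whose order divides that of $W$. The Frobenius endomorphism $\Fr$ acts on the character lattice $X^*(\sS)$. We set
\[
R_f=\Sym(X^*(\sS)\otimes k)^{W_f},\qquad \overline R_f=R_f/(\Fr(r)-r : r\in R_f),\qquad \Omega^j_f=\textstyle\bigwedge^j\Omega_{\overline R_f/k}.
\]
We grade these by \emph{weight}: characters have weight one and the exterior derivative preserves weights. For $f'\leq f$ we have $R_{f'}\subset R_f$. For each $j$ we therefore obtain a complex of graded vector spaces
\[
\Omega^j_\bullet:\qquad\bigoplus_{\dim f=0}\Omega^j_f\longrightarrow\bigoplus_{\dim f=1}\Omega^j_f\longrightarrow\cdots .
\]
We write $H^s(\Omega^j_\bullet)_w$ for the part of weight $w$ of its $s$-th cohomology.

\begin{Thm}\label{Thm-sc}
Let $G$ be a simply connected, absolutely almost simple group over $F$, and let $\ell\neq p$ be a prime that does not divide the order of its Weyl group. Then for all $i\geq0$
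\[
H^i(G(F),\F_\ell)\simeq\bigoplus_{s+2w-j=i}H^s(\Omega^j_\bullet)_w .
\]
\end{Thm}

We use the following known results. Let $\sG$ be a connected reductive $\F_q$-group with maximal torus $\sS$.
\begin{enumerate}
\item[\textbf{(F1)}] If $\ell$ does not divide the order of the Weyl group, then restriction identifies $H^*(\sG(\Fbar))$ with the Weyl group invariants in $H^*(\sS(\Fbar))\simeq\Sym(X^*(\sS)\otimes k)$, where characters have degree two. This follows from the comparison with the classifying space of the complex group (\cite[Theorem~1.4]{FM}).
\item[\textbf{(F2)}] The natural map $B\sG(\F_q)\to(B\sG(\Fbar)^\wedge)^{h\Fr}$ induces an isomorphism in cohomology (\cite[Theorem~12.2]{Friedlander} and \cite{FM}; see \cite[\S1]{GL} for this formulation).
\end{enumerate}

We first produce an additional symmetry. Let $\mu\subset\mathbb Z_\ell^\times$ be the group of $(\ell-1)$-st roots of unity, which we identify with $k^\times$.

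\begin{Lemma}\label{Lemma-model}
There is a diagram $f\mapsto X_f$ of simply connected spaces with commuting actions of $\Fr$ and $\mu$ that has the following properties.
\begin{enumerate}
\item[(a)] It is joined to the diagram $f\mapsto B\sG_f(\Fbar)^\wedge$ by $\Fr$-equivariant objectwise weak equivalences.
\item[(b)] We have $H^*(X_f)=R_f$, compatibly with $f$ and $\Fr$, where weight $w$ is placed in degree $2w$. An element $\zeta\in\mu$ acts on $H^{2w}(X_f)$ by $\zeta^w$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write the torsion group $\sS(\Fbar)$ as $S_\ell\times S'$, where $S_\ell$ is its $\ell$-primary part. Let $N_f$ be the group of $\Fbar$-points of the normalizer of $\sS$ in $\sG_f$. Then $N_f/S'$ is an extension of $W_f$ by $S_\ell$. We claim that these extensions split compatibly with $f$ and $\Fr$.

The alcove determines a Borel subgroup of each $\sG_f$. Its simple roots correspond to the simple affine roots over $F^{\mathrm{ur}}$ that vanish on $f$. Hence they are the disjoint union of the simple roots of the groups $\sG_g$, where $g\geq f$ runs through the faces of codimension one. Choose an $\Fr$-stable pinning of $\sG_g$ for every face $g$ of codimension one. These choices give compatible $\Fr$-stable pinnings of all the groups $\sG_f$.

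The associated representatives $n_\alpha\in N_f$ of the simple reflections are permuted by $\Fr$. They satisfy the braid relations and $n_\alpha^2=\alpha^\vee(-1)$ (\cite[8.1.4 and 9.3.2]{Springer}). Since $\ell$ is odd, $\alpha^\vee(-1)$ lies in $S'$. Thus the $n_\alpha$ define the desired sections $W_f\to N_f/S'$.

We obtain $\Fr$-equivariant maps of diagrams of groups
\[
\sG_f(\Fbar)\longleftarrow N_f\longrightarrow S_\ell\rtimes W_f .
\]
They induce isomorphisms in cohomology, by (F1) and because $W_f$ and $S'$ are locally finite groups without elements of order $\ell$. All three groups have cohomology $R_f$. In particular their first homology vanishes. By \cite[VII.3.2]{BK}, their completed classifying spaces are simply connected and have the same cohomology. The induced maps of completions are weak equivalences (\cite[I.5.5]{BK}).

Put $X_f=B(S_\ell\rtimes W_f)^\wedge$, and let $\mu$ act by multiplication on $S_\ell$ and trivially on $W_f$. This action commutes with $\Fr$ and with the maps of the diagram, and it has the stated effect on cohomology.
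\end{proof}

The next lemma is a twisted form of the Hochschild--Kostant--Rosenberg theorem. We need it to be natural at the level of complexes. We denote by $\Barc(-,-,-)$ the unnormalized two-sided bar complex. In $\Barc(R_f,R_f\otimes R_f,R_f)$, we let $a\otimes b$ act on the left module by $a\Fr(b)$ and on the right module by $ab$.

\begin{Lemma}\label{Lemma-HKR}
The ring $\overline R_f$ is a polynomial ring in at most $\rho$ variables. There is a weight-preserving quasi-isomorphism
\[
\Barc(R_f,R_f\otimes R_f,R_f)\longrightarrow\bigoplus_j\Omega^j_f
\]
that is natural in $f$. Here the target has zero differential and $\Omega_f^j$ lies in homological degree $j$.
\end{Lemma}

\begin{proof}
Write $\bar r$ for the image of $r\in R_f$ in $\overline R_f$, and put $\delta(a\otimes b)=\bar a\,d\bar b$. We define the map by
\[
r[u_1|\cdots|u_j]r'\longmapsto\bar r\,\bar r'\,\delta(u_1)\wedge\dots\wedge\delta(u_j).
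\]
Both module structures induce the homomorphism $a\otimes b\mapsto\bar a\bar b$ to $\overline R_f$, and $\delta$ is a derivation with respect to it. Hence the image of a boundary is a telescoping sum and vanishes. The map is visibly natural.

The ring $R_f$ is a polynomial ring, because $W_f$ is a reflection group of order prime to $\ell$. The endomorphism $\Fr$ acts on $X^*(\sS)$ as $q\tau$, where $\tau$ is an automorphism of the irreducible root system of $G$ over $F^{\mathrm{ur}}$. Every prime dividing the order of the automorphism group of an irreducible root system divides the order of its Weyl group. Hence $\Fr$ acts on $R_f$ with order prime to $\ell$.

We can therefore choose homogeneous polynomial generators $y_1,\dots,y_\rho$ of $R_f$ such that $y_1,\dots,y_b$ are fixed by $\Fr$, while $\Fr-1$ preserves the span of the others and is invertible on it. Then $\overline R_f=k[y_1,\dots,y_b]$.

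Resolve the right module by the Koszul complex on the elements $z_i=1\otimes y_i-y_i\otimes1$. This shows that the homology of the bar complex is the Koszul homology of the sequence $\Fr(y_i)-y_i$ in $R_f$. In degree $j$ it is the free $\overline R_f$-module on the antisymmetrizations of $[z_{i_1}|\cdots|z_{i_j}]$ with $i_1<\dots<i_j\leq b$. Our map sends such a class to $j!\,dy_{i_1}\wedge\dots\wedge dy_{i_j}$, and $j!$ is invertible by \eqref{eqn-bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-sc}]
By Proposition \ref{Prop-diagram}, (F2) and Lemma \ref{Lemma-model}(a), $H^*(G(F))$ is the cohomology of $\Tot C^*(X_f^{h\Fr})$, where $C^*$ now denotes singular cochains.

The space $X_f^{h\Fr}$ is the pullback of the fibration $X_f^{[0,1]}\to X_f\times X_f$ along $(1,\Fr)$. The base is simply connected and has finite-dimensional cohomology in each degree. By the Eilenberg--Moore theorem (\cite[Chapter~7]{McCleary}), the chain map
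\[
\Barc\bigl(C^*(X_f),C^*(X_f\times X_f),C^*(X_f^{[0,1]})\bigr)\longrightarrow C^*(X_f^{h\Fr})
\]
is a quasi-isomorphism. This map is the product of the two pullbacks in bar length zero and vanishes in positive length, so it is strictly natural in $f$. Let $K$ be the complex obtained by applying $\Tot$ to the left-hand side. Then $K$ computes $H^*(G(F))$ and carries an action of $\mu$.

A term of $K$ with face dimension $s$, bar length $j$ and cochain degree $c$ has total degree $s-j+c$. We filter $K$ by the subcomplexes on which $s-j\geq a$. This filtration is exhaustive and is zero for $a>\rho$. Hence its spectral sequence $E_r^{a,c}$ converges to $H^{a+c}(G(F))$.

By Lemma \ref{Lemma-model}(b), the rows of $E_1$ with $c$ odd vanish, and the row $c=2w$ is the part of weight $w$ of $\Tot\Barc(R_f,R_f\otimes R_f,R_f)$. Lemma \ref{Lemma-HKR} now gives
\[
E_2^{a,2w}\simeq\bigoplus_{s-j=a}H^s(\Omega^j_\bullet)_w .
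\]
Only $0\leq s,j\leq\rho$ contribute, so $E_2^{a,c}=0$ unless $|a|\leq\rho$.

Suppose that $d_r:E_r^{a,c}\to E_r^{a+r,c-r+1}$ is non-zero for some $r\geq2$. Then $r\leq2\rho$. On the other hand, $d_r$ commutes with $\mu$, and $\zeta\in\mu$ acts on the row $c=2w$ by $\zeta^w$. Hence $r-1$ is a positive multiple of $2(\ell-1)$. By \eqref{eqn-bound} this gives $r\geq2\ell-1>2\rho$, a contradiction. Thus $E_2=E_\infty$.
\end{proof}

\begin{Rem}
Let $G$ be any connected reductive group with $\ell\nmid|W|$, and let $Z$ be its maximal central torus. The isogeny $G_{\mathrm{sc}}\times Z\to G$ has degree prime to $\ell$. On $F$-points it has a finite kernel and a compact abelian cokernel, both of exponent prime to $\ell$. Hence $H^*(G(F))$ consists of the $G(F)$-invariants in $H^*(G_{\mathrm{sc}}(F)\times Z(F))$. The group $G_{\mathrm{sc}}(F)$ is a product of groups as in Theorem \ref{Thm-sc}, over finite extensions of $F$.
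\end{Rem}

If $G$ is split, then $\Fr$ acts in weight $w$ by $q^w$. In that case $\overline R_f$ is obtained by setting to zero the basic invariants of $W_f$ whose degree is not divisible by $e$. We give two applications.

\begin{Cor}
Suppose that $\ell>\max(n,2)$ and that $e$ is odd. Then $\dim H^i(\Sp_{2n}(F),\F_\ell)$ is the coefficient of $t^iz^n$ in
\[
\frac1{1-z}\prod_{j\geq1}\frac{1+t^{2ej-(-1)^j}z^e}{1-t^{2ej}z^e}.
\]
\end{Cor}

\begin{proof}
The faces of dimension $s$ correspond to the decompositions $n=n_0+\dots+n_{s+1}$ with $n_0,n_{s+1}\geq0$ and $n_1,\dots,n_s>0$. For such a face,
\[
\sG_f=\Sp_{2n_0}\times\GL_{n_1}\times\dots\times\GL_{n_s}\times\Sp_{2n_{s+1}}.
\]
For $\nu\leq n$, let $U_\nu$ and $M_\nu$ be the graded duals of the algebras of forms $\Omega^*$ attached to $\GL_\nu$ and $\Sp_{2\nu}$. The Levi embeddings make $U=\bigoplus U_\nu$ an algebra and $M=\bigoplus M_\nu$ a $U$-module, in ranks up to $n$. The dual of $\Omega^*_\bullet$ is the part of rank $n$ of the normalized bar complex computing $\Tor^U(M,M)$.

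Put $m=\lfloor\nu/e\rfloor$. The rings $\overline R$ for $\GL_\nu$ and $\Sp_{2\nu}$ are freely generated by the coefficients of the polynomials $\prod_{i\leq m}(1-x_iT^e)$ and $\prod_{i\leq m}(1-x_i^2T^{2e})$, where $x_i$ has weight $e$. The Levi embeddings concatenate the lists $(x_i)$ and pad them with zeros. By Solomon's theorem (\cite{Solomon}), which is valid as $\ell>\max(m,2)$, the two algebras of forms are the $S_m$-invariants in $(\Omega^*_{k[x]})^{\otimes m}$ and $(\Omega^*_{k[x^2]})^{\otimes m}$.

Hence, in ranks up to $n$, the algebra $U$ is free graded commutative. It has one generator of rank one and degree zero, and for each $j\geq1$ two generators of rank $e$ and degrees $2ej$ and $2ej-1$. The latter are dual to $x^j$ and $x^{j-1}dx$. The module $M$ is the quotient of $U$ by the generators with $j$ odd. Thus $\Tor^U(M,M)$ is obtained from $M$ by adjoining, for each odd $j$, an exterior generator of degree $2ej+1$ and a divided power generator of degree $2ej$, both of rank $e$. The claim follows from Theorem \ref{Thm-sc}.
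\end{proof}

\begin{Ex}
Let $G$ be of type $G_2$, let $\ell\geq5$ and $e>1$. The degrees of $W_f$ are $(2,6)$, $(2,3)$ and $(2,2)$ at the vertices, $(1,2)$ at each edge, and $(1,1)$ at the alcove. If $e>2$, only vertices contribute in positive weight. If $e=2$, then in positive weight the forms at the vertex of type $A_1\times A_1$ surject onto the sum of the forms at its two edges. The forms at the vertex of type $A_2$ map isomorphically to those at the third edge. Put $P_d=(1+t^{2d-1})/(1-t^{2d})$. The Poincar\'e series of $H^*(G(F),\F_\ell)$ is then
\[
P_2P_6+(P_2-1)^2\ \text{ if }e=2,\qquad P_3+P_6-1\ \text{ if }e=3,\qquad P_6\ \text{ if }e=6,
\]
and it is $1$ for all other $e>1$.
\end{Ex}

\section{Cohomology of general linear groups}

In this section $\ell$ is again an arbitrary prime different from $p$. Let $D=k[x]\otimes\Lambda[y,u]$, with $x$, $y$ and $u$ of degrees $2e$, $2e-1$ and $1$. Let $D'=k\oplus(x,y)D$ be the subring spanned by all monomials other than $u$.

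\begin{Thm}\label{Thm-GL}\leavevmode
\begin{enumerate}
\item[(a)] Formula \eqref{eqn-GL} holds for every prime $\ell\neq p$.
\item[(b)] Put $m=\lfloor n/e\rfloor$ and suppose that $\ell$ is odd and $\ell>m$. Then, as graded rings,
\[
H^*(\GL_n(F),\F_\ell)\simeq
\begin{cases}
(D^{\otimes m})^{S_m}&\text{if }e\mid n,\\
\Lambda[v]\otimes(D'^{\otimes m})^{S_m}&\text{if }e\nmid n,
\end{cases}
\]
where $v$ has degree one.
\end{enumerate}
\end{Thm}

We first recall Quillen's results. Direct sum and the diagonal make
\[
\cA:=H_*(\cV)=\bigoplus_nH_*(\GL_n(\F_q))
\]
a graded commutative bialgebra. By \cite[Theorem~3]{Quillen72},
\begin{equation}\label{eqn-Quillen}
\cA=k[\sigma,a_1,a_2,\dots]\otimes\Lambda[b_1,b_2,\dots].
\end{equation}
Here $\sigma$ is the class of a point in rank one. The classes $a_j$ and $b_j$ have rank $e$. They are the images of generators of $H_{2ej}(\F_{q^e}^\times)$ and $H_{2ej-1}(\F_{q^e}^\times)$ under $\F_{q^e}^\times\subset\GL_e(\F_q)$.

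Moreover, $H^*(\GL_n(\Fbar))$ restricts isomorphically onto the symmetric polynomials in the cohomology of the diagonal torus (\cite{Quillen72,FM}). Hence the analogue of $\cA$ over $\Fbar$ is $\overline\cA=k[\sigma,\bar a_1,\bar a_2,\dots]$, where $\bar a_i\in H_{2i}(\Fbar^\times)$ is dual to the $i$-th power of a fixed generator of $H^2$.

A simplicial groupoid $\mathcal Y$ has a spectral sequence $E^r(\mathcal Y)$ converging to $H_*(\mathcal Y)$, whose first page in filtration $s$ is $H_*(\mathcal Y_s)$. For $r\geq2$, the Eilenberg--Zilber theorem gives $E^r(\mathcal Y\times\mathcal Y')=E^r(\mathcal Y)\otimes E^r(\mathcal Y')$. For $\cZ$ the first page is the Hochschild complex of $\cA$. By \eqref{eqn-Quillen} and the standard computation of Hochschild homology for polynomial and exterior algebras,
\begin{equation}\label{eqn-HH}
E^2(\cZ)=\cA\otimes\Lambda[d\sigma,da_1,da_2,\dots]\otimes\Gamma[db_1,db_2,\dots].
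\end{equation}
Here $d\alpha$ is the class of $1\otimes\alpha$. It has the same rank as $\alpha$, and its total degree is larger by one.

To show that this spectral sequence degenerates, we compare it with a simpler one. Let $\cB$ be the simplicial groupoid obtained from $\cZ$ by forgetting $V_0$. Its $s$-simplices are the tuples $(V_1,\dots,V_s)$, and its outer face maps discard $V_1$ and $V_s$.

\begin{Lemma}\label{Lemma-bar}
The spectral sequence of $\cB$ degenerates at $E^2$.
\end{Lemma}

\begin{proof}
The first page is the bar complex of $\cA$ for the augmentation with $\sigma\mapsto1$. An isomorphism $\F_q^\infty\oplus\F_q^\infty\simeq\F_q^\infty$ gives a simplicial direct sum map $\cB\times\cB\to\cB$. Together with the diagonal, it makes $E^r(\cB)$ a spectral sequence of Hopf algebras. On $E^2$ the product is the shuffle product and the coproduct is deconcatenation. Thus
\[
E^2(\cB)=\Tor^{\cA}(k,k)=\Lambda\bigl[[\sigma-1],[a_1],[a_2],\dots\bigr]\otimes\Gamma\bigl[[b_1],[b_2],\dots\bigr].
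\]
The primitive elements are spanned by the displayed classes of filtration one. Those of odd total degree form the span $I$ of $[\sigma-1]$ and the $[a_j]$.

Let $\overline\cB$ be the analogue of $\cB$ over $\Fbar$. Then $E^2(\overline\cB)$ is the exterior algebra on $[\sigma-1]$ and the $[\bar a_i]$. These classes have filtration one, so the spectral sequence of $\overline\cB$ degenerates.

We claim that extension of scalars $\cB\to\overline\cB$ is injective on $I$. The embedding $\F_{q^e}^\times\to\GL_e(\Fbar)$ is conjugate to $\lambda\mapsto\mathrm{diag}(\lambda,\lambda^q,\dots,\lambda^{q^{e-1}})$. With $\bar a_0=\sigma$, the image of $a_j$ is therefore a non-zero multiple of
\[
\sum_{i_0+\dots+i_{e-1}=ej}\ \prod_{\nu=0}^{e-1}q^{\nu i_\nu}\bar a_{i_\nu}.
\]
Modulo the square of the augmentation ideal this equals $e\,\bar a_{ej}$. As $e$ divides $\ell-1$, the claim follows.

Suppose that $d^r$ is the first non-zero differential of $\cB$ with $r\geq2$. Since it is a derivation, we can choose an algebra generator $\xi$ of least total degree with $d^r\xi\neq0$, and $d^r$ vanishes in all smaller degrees. Since $d^r$ is also a coderivation, $d^r\xi$ is primitive. The generator $\xi$ has filtration at least two. So it is a divided power of some $[b_j]$ and has even total degree. Hence $d^r\xi\in I$. But $d^r\xi$ maps to zero in $E^r(\overline\cB)$, which contradicts the claim.
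\end{proof}

\begin{Lemma}\label{Lemma-shear}
The spectral sequence of $\cZ$ degenerates at $E^2$.
\end{Lemma}

\begin{proof}
View $\cV$ as a constant simplicial groupoid, and consider the simplicial map
\[
\cZ\longrightarrow\cV\times\cB,\qquad(V_0,\dots,V_s)\longmapsto\bigl(V_0\oplus\dots\oplus V_s,\,(V_1,\dots,V_s)\bigr).
\]
Write the coproduct of $\cA$ as $\alpha\mapsto\sum\alpha'\otimes\alpha''$. On first pages the map is
\[
\alpha_0\otimes\alpha_1\otimes\dots\otimes\alpha_s\longmapsto\sum\pm\,\alpha_0\alpha_1'\cdots\alpha_s'\otimes[\alpha_1''|\cdots|\alpha_s''] .
\]
This is a map of complexes of $\cA$-modules, with $\cA$ acting on the first factor.

The bialgebra $\cA[\sigma^{-1}]$ is non-negatively graded, and its part of degree zero is the group algebra of $\mathbb Z$. Hence it has an antipode $\chi$. After inverting $\sigma$ in the first factor, the above map therefore becomes bijective. Its inverse is given by the same formula with $\chi(\alpha_i')$ in place of $\alpha_i'$.

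Localization is exact, so the kernel of $E^2(\cZ)\to E^2(\cV\times\cB)$ consists of elements killed by a power of $\sigma$. By \eqref{eqn-Quillen} and \eqref{eqn-HH}, this kernel is zero. The spectral sequence $E^r(\cV\times\cB)=\cA\otimes E^r(\cB)$ degenerates by Lemma \ref{Lemma-bar}. By induction on $r\geq 2$, all differentials $d^r$ of $\cZ$ vanish as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-GL}]
By Proposition \ref{Prop-cyclic} and Lemma \ref{Lemma-shear}, $\dim H^i(\GL_n(F))$ is the dimension of the part of \eqref{eqn-HH} of rank $n$ and total degree $i$. The classes $\sigma$ and $d\sigma$ contribute the factor $(1+tz)/(1-z)$. The classes $b_j$ and $da_j$ contribute the numerator of the $j$-th factor in \eqref{eqn-GL}. The powers of $a_j$ and the divided powers of $db_j$ contribute its denominator. This proves (a).

For (b), note that direct sum makes $H_*(\cZ)$ a graded commutative algebra, compatibly with the spectral sequence. For $\nu>0$, the tuples in $\cZ^{(\nu)}$ with a single non-zero entry form a simplicial subgroupoid whose realization is equivalent to $S^1\times B\GL_\nu(\F_q)$. If $\alpha\in\cA$ has rank $\nu$, then the image of $[S^1]\times\alpha$ lifts $d\alpha$ to $H_*(\cZ)$. We denote this lift by $d\alpha$ as well.

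Let $\mathcal F$ be the free graded commutative algebra on $\sigma$, $d\sigma$ and all $a_j$, $b_j$, $da_j$, $db_j$. Only divided powers of order at most $m<\ell$ occur in rank $n$. By \eqref{eqn-HH} and Lemma \ref{Lemma-shear}, the part $\mathcal F_n$ of rank $n$ therefore maps isomorphically onto $H_*(\cZ^{(n)})$.

Put $Y=S^1\times B\F_{q^e}^\times$, which maps to the realization $|\cZ^{(e)}|$. The Galois group of $\F_{q^e}/\F_q$ acts on $\F_{q^e}^\times$ through conjugation in $\GL_e(\F_q)$. So the pullback in cohomology lands in the Galois invariants of $H^*(Y)$. These invariants form the ring $D$, with $u$ coming from $S^1$. Up to non-zero scalars, the basis of the graded dual $D^\vee$ that is dual to the monomials maps to the classes
\[
\sigma^e,\qquad e\,\sigma^{e-1}d\sigma,\qquad a_j,\ b_j,\ da_j,\ db_j\quad(j\geq1).
\]
The second of these is the image of the basis vector $u^\vee$ dual to $u$.

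Suppose that $n=em$. The direct sum map $Y^m\to|\cZ^{(n)}|$ induces a map $\Sym^m(D^\vee)\to\mathcal F_n$. It matches the monomial bases up to non-zero scalars and is thus bijective. Dually, pullback is a ring isomorphism $H^*(\cZ^{(n)})\to(D^{\otimes m})^{S_m}$.

Suppose that $n>em$. Consider the map $Y^m\times S^1\to|\cZ^{(n)}|$ obtained by also adding the circle in rank one and a fixed space of dimension $n-em-1$. It is surjective in homology. Hence pullback embeds $H^*(\cZ^{(n)})$ in $(D^{\otimes m})^{S_m}\otimes\Lambda[v']$, where $v'$ comes from the last circle.

The quotient of $\mathcal F_n$ by the multiples of $d\sigma$ is $\Sym^m(D^\vee/ku^\vee)$. The linear forms on this quotient pull back to exactly $(D'^{\otimes m})^{S_m}$. The class $v$ dual to $\sigma^{n-1}d\sigma$ pulls back to $v'+e(u_1+\dots+u_m)$, where $u_i$ is the class $u$ in the $i$-th factor. So the image contains $\Lambda[v]\otimes(D'^{\otimes m})^{S_m}$. Since $e\nmid n$, every monomial of rank $n$ that does not involve $d\sigma$ is divisible by $\sigma$. Replacing one factor $\sigma$ by $d\sigma$ is then a bijection onto the remaining monomials. Hence this subring has the same Poincar\'e series as $\mathcal F_n$ and is the whole image. Part (b) now follows from Proposition \ref{Prop-cyclic}.
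\end{proof}

\end{document}
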